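\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\res}{{\rm res}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
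\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Adaptive remeshing is optimal among all shape-regular meshes]{Adaptive remeshing is optimal among all shape-regular meshes:\\ Finite elements and hierarchical B-splines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study adaptive Galerkin methods which generate a new mesh in every step, for coercive second-order problems in any dimension $d\ge2$. The algorithm stores only a size function, lowers it where the D\"orfler criterion marks, and passes it to an arbitrary generator. Consecutive meshes and spaces need not be nested. We prove linear convergence and instance optimality for every marking parameter $0<\theta<1$. Optimality holds with respect to \emph{all} shape-regular triangulations, and not only the refinements of one initial mesh. The theory covers Lagrange elements on unstructured meshes as well as hierarchical B-splines. In particular, up to patchwise data oscillations and a constant factor, splines of maximal smoothness need no more elements than the best continuous finite element approximation of the same degree on any shape-regular mesh.
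\end{abstract}

\keywords{Adaptivity; remeshing; non-nested spaces; instance optimality; isogeometric analysis.}
\subjclass[2020]{41A15, 65N12, 65N30, 65N50}
\maketitle

%==========================================================
\section{Introduction}

\subsection{Adaptivity beyond one family of nested meshes}
The theory of adaptive finite element methods (FEM) starts from an initial mesh and a refinement rule. It shows that the adaptive algorithm converges as fast as the best meshes which this rule can produce \cite{doerfler,bdd,stevenson,ckns,axioms}. For linear elements in 2D, a modified maximum strategy is even instance optimal \cite{dks}. Recent preprints treat arbitrary marking parameters \cite{ds}, maximum marking \cite{li}, and the dependence on the polynomial degree \cite{cdgv}. For isogeometric FEM (IGAFEM), optimal rates are proved in \cite{ghp,bg} for hierarchical splines and in \cite{gp} for T-splines; see the survey \cite{survey}. This theory leaves two basic questions open.

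The first one concerns the algorithm. Many engineering codes do not refine a given mesh. They turn the error indicators into a size function and call a mesh generator again \cite{peraire,zz87,fg}. Consecutive spaces are then unrelated, and the usual tools (Pythagoras identity, discrete reliability, overlay of meshes) are unavailable. We are not aware of a proof of linear convergence or of optimal rates for such a method.

The second one concerns the word \emph{optimal}. Could another initial mesh, an unstructured mesh, or a space of lower smoothness do much better? Besov embeddings give partial answers \cite{bddp,gantumur}. Within one family of meshes, continuous and discontinuous elements are known to be equally good \cite{bn,veeser}. For smooth splines, the question is raised in \cite{survey}, where an experiment shows that higher smoothness can reduce the rate. The optimality results for IGAFEM therefore do not show that it can compete with standard FEM.

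The present work answers both questions. The common reason is that a suitable error estimator depends, up to constants, only on the size function and not on the mesh or the space.

\subsection{Model problem}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz polytope. Given $f\in L^2(\Omega)$, we seek $u\in H_0^1(\Omega)$ with
\begin{equation}\label{eq:problem}
 \LL u:=\LL_0u+\KK u=f,\qquad\text{where}\quad \LL_0v:=-\Div(A\nabla v),\quad \KK v:=b\cdot\nabla v+cv.
\end{equation}
As in \cite{ghp}, the matrix $A\in W^{1,\infty}(\Omega)$ is symmetric and uniformly positive definite, $b,c\in L^\infty(\Omega)$, and the bilinear form $a(w,v):=(A\nabla w,\nabla v)+(\KK w,v)$ is coercive on $H_0^1(\Omega)$. Hence, $\LL$ and $\LL_0$ are isomorphisms from $H_0^1(\Omega)$ onto $H^{-1}(\Omega)$. Problems on $\gamma(\Omega)$ with $\gamma,\gamma^{-1}\in W^{2,\infty}$ take this form after pull-back, and all meshes are then meshes of the parameter domain $\Omega$.

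\subsection{Outline \& Contributions}
Section~\ref{sec:abstract} formulates four assumptions (D1)--(D4) on a \emph{single} discretization, together with the remeshing loop (Algorithm~\ref{alg}). No assumption relates two discretizations. The main result is Theorem~\ref{thm:main}. It states linear convergence and, for every $0<\theta<1$, the optimality property
\begin{equation}\label{eq:intro}
 \norm{\nabla(u-U_\ell)}{L^2(\Omega)}\le\err(\cS)\qquad\text{whenever}\quad C_{\rm opt}\,(\#\TT_0+\#\cS)\le\#\TT_\ell.
\end{equation}
Here, $U_\ell$ is the Galerkin solution on the $\ell$-th mesh $\TT_\ell$, the competitor $\cS$ is an arbitrary shape-regular triangulation, and $\err(\cS)$ is the best approximation error on $\cS$ plus data oscillations.

Section~\ref{sec:examples} applies this to Lagrange elements and to hierarchical splines (Theorem~\ref{thm:examples}). For linear elements, the result holds with the classical residual estimator and the classical total error. For splines, we also obtain that the algorithm of \cite{ghp} attains every rate which is possible for $\err(\cS)$. Sections~\ref{sec:proof} and~\ref{sec:proof2} contain the proofs.

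Three results replace nestedness. Proposition~\ref{prop:compare} compares local polynomial approximation errors on unrelated meshes and sums them over all scales. Proposition~\ref{prop:rigid} shows that a good piecewise polynomial approximation of $u$ is close to a single polynomial on each patch, so that a particular position of the facets gives no advantage. Proposition~\ref{prop:local} shows that the indicators of the Galerkin solution are controlled by nearby approximation errors of $u$, up to an arbitrarily small global remainder. The proofs use Savar\'e's translation argument \cite{savare}, an off-diagonal estimate of the kind familiar from wavelet methods \cite{cdd}, and the tail summability criterion from \cite{axioms}. For refinement-based FEM, optimal rates for all $\theta<1$ are due to \cite{ds}, and instance optimality without coarsening goes back to \cite{dks}.

The polynomial degree is fixed throughout, and integrals and linear systems are treated exactly. We do not cover anisotropic meshes, discontinuous $A$, or updates which increase the size function.

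\subsection{General notation}
We write $\norm{\cdot}{D}$ for the $L^2(D)$-norm, $B(x,r)$ for open balls, and $\Omega(x,r):=\Omega\cap B(x,r)$. We fix $p\ge1$ and let $\PP$ be either the space $\mathbb P_p$ of polynomials of total degree $\le p$ or the space $\mathbb Q_p$ of polynomials of degree $\le p$ in each variable. The constants hidden in $\lesssim$ and $\simeq$ depend only on $\Omega$, $\LL$, $\PP$, and the parameters of the statement at hand. For quantities indexed by elements, we abbreviate, e.g., $\eta(\cA)^2:=\sum_{T\in\cA}\eta(T)^2$.

We use the following properties of Lipschitz domains without further mention. For $x\in\overline\Omega$ and $r\le\diam\Omega$, the set $\Omega(x,r)$ contains a ball of radius $\simeq r$, and so does $B(x,r)\setminus\Omega$ if $x\in\partial\Omega$. Moreover, any two points $x,y\in\Omega$ are joined by a path in $\Omega$ of length $\lesssim|x-y|$. Finally, since $A$ is Lipschitz, we have the inverse estimate
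\begin{equation}\label{eq:inverse}
 r\,\norm{\LL_0P}{\Omega(x,r)}\lesssim\norm{\nabla P}{B(x,r)}\qquad\text{for all }P\in\PP\text{ and }r\lesssim\diam\Omega.
\end{equation}

%==========================================================
\section{Adaptive remeshing}\label{sec:abstract}

\subsection{Size functions and discretizations}
A \emph{size function} is a map $h:\overline\Omega\to(0,\diam\Omega]$ with $|h(x)-h(y)|\le|x-y|$. Its complexity is
\[
 N(h):=\int_\Omega h(x)^{-d}\,dx.
\]
Fix $0<\kappa<1$. A \emph{discretization for $h$} consists of a finite mesh $\TT$, points $x_T\in T$ and patches $D_T$ for $T\in\TT$, and a space $\XX\subset H_0^1(\Omega)$. With $h_T:=h(x_T)$, we require the following.
\begin{enumerate}
\item[\bf(D1)] \textbf{Elements are not too small.} The elements are compact sets with union $\overline\Omega$ and pairwise intersections of measure zero, and $|T|\ge\kappa h_T^d$.
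\item[\bf(D2)] \textbf{Patches are not too large.} The set $D_T\subseteq\Omega$ is open and connected, $\diam D_T\le h_T/4$, and $\Omega(x,\kappa h_T)\subseteq D_T$ for all $x\in T$.
\item[\bf(D3)] \textbf{Local projection.} There is a linear projection $J$ from $H_0^1(\Omega)$ onto $\XX$ with
\[
 \norm{\nabla(v-Jv)}{T}+h_T^{-1}\norm{v-Jv}{T}\le\kappa^{-1}\min_{P\in\PP}\norm{\nabla(v-P)}{D_T}
\]
for all $T\in\TT$ and $v\in H_0^1(\Omega)$.
\item[\bf(D4)] \textbf{Dimension.} It holds that $\dim\XX\le\kappa^{-1}\#\TT$.
\end{enumerate}
The functions in $\XX$ need not be piecewise polynomial. Assumption (D4) serves only to translate numbers of elements into degrees of freedom.

We collect some immediate consequences. Since $T\subseteq\overline{D_T}$, we have
\begin{equation}\label{eq:comparable}
 \tfrac34h_T\le h\le\tfrac54h_T\quad\text{on }\overline{D_T},\qquad\text{and hence}\qquad\#\TT\simeq N(h).
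\end{equation}
By comparison of volumes, for all $y\in\R^d$, $r>0$, and $M\ge1$,
\begin{equation}\label{eq:packing}
 \#\{T\in\TT:\ r/M\le h_T\le Mr,\ |x_T-y|\le Mr\}\le C(M).
\end{equation}
In particular, the patches have bounded overlap. For $R\ge1$, we call $T,T'\in\TT$ \emph{$R$-near} if $|x_T-x_{T'}|\le R\min\{h_T,h_{T'}\}$. In this case, $h_{T'}\le(1+R)h_T$. For $\cA\subseteq\TT$, let $\Pi^R(\cA)$ be the set of all elements which are $R$-near to some element of $\cA$. Then $\#\Pi^R(\cA)\le C(R)\#\cA$, and $\Pi^R(\Pi^{R'}(\cA))\subseteq\Pi^{R''}(\cA)$ with $R''$ depending only on $R$ and $R'$.

\subsection{Error estimator}
Let $U\in\XX$ be the Galerkin solution, i.e., $a(U,V)=(f,V)$ for all $V\in\XX$. We use the indicators
\begin{equation}\label{eq:eta}
 \eta(T)^2:=\min_{P\in\PP}\Big(\norm{\nabla(U-P)}{D_T}^2+h_T^2\,\norm{f-\KK U-\LL_0P}{D_T}^2\Big),\qquad \eta:=\eta(\TT).
\end{equation}
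Each of them is a least-squares problem with fewer than $\dim\PP$ unknowns. It combines polynomial patch recovery in the spirit of \cite{zz92} with the volume residual of the recovered polynomial.

\subsection{Adaptive algorithm}
Quantities which belong to the same discretization carry the same index.

\begin{algorithm}\label{alg}
\textbf{Input:} Size function $h_0$, parameters $0<\theta\le1$ and $C_{\rm min}\ge1$.\\
\textbf{Loop:} For $\ell=0,1,2,\dots$, perform the steps {\rm(i)--(iv)}.
\begin{itemize}
\item[\rm(i)] Generate any discretization for $h_\ell$ which satisfies {\rm(D1)--(D4)}.
\item[\rm(ii)] Compute $U_\ell$ and the indicators $\eta_\ell(T)$. Stop if $\eta_\ell=0$.
\item[\rm(iii)] Choose $\MM_\ell\subseteq\TT_\ell$ with $\theta\eta_\ell^2\le\eta_\ell(\MM_\ell)^2$, whose cardinality is minimal up to the factor $C_{\rm min}$.
\item[\rm(iv)] Define $\displaystyle h_{\ell+1}(x):=\min\Big\{h_\ell(x),\ \min_{T\in\MM_\ell}\big(\tfrac12h_\ell(x_T)+|x-x_T|\big)\Big\}$.
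\end{itemize}
\textbf{Output:} Meshes $\TT_\ell$, Galerkin solutions $U_\ell$, and estimators $\eta_\ell$.
\end{algorithm}

Clearly, $h_{\ell+1}$ is again a size function. The generator in Step~(i) may move every node and may change the type of the space from one step to the next. Only $\kappa$ and $\PP$ are fixed.

\subsection{Competing meshes and data oscillations}
For $\sigma\ge1$, let $\mathbb S_\sigma$ be the set of \emph{all} conforming simplicial triangulations $\cS$ of $\overline\Omega$ in which the ratio of diameter and inradius of every simplex is at most $\sigma$. For $S\in\cS$, let $h_S:=\diam S$, and let $\Omega_S$ be the union of all simplices which touch $S$. Consider functions $V\in H_0^1(\Omega)$ which coincide on each $S\in\cS$ with a polynomial $V_S\in\PP$. For a fixed $q\in\N_0$, we define
\begin{equation}\label{eq:osc}
\begin{split}
 \osc(V,S)&:=h_S\min_{Q\in\mathbb P_q}\norm{f-\LL V_S-Q}{\Omega_S},\\
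 \err(\cS)&:=\inf_V\big(\norm{\nabla(u-V)}{\Omega}+\osc(V,\cS)\big).
\end{split}
\end{equation}
If the coefficients are polynomials and $q$ is large enough, then $\osc(V,S)$ is just $h_S$ times the distance of $f$ from $\mathbb P_q$ in $L^2(\Omega_S)$. The difference from the usual volume oscillations is that one polynomial $Q$ has to serve on the whole patch; see Remark~\ref{rem:osc}.

\subsection{Main theorem}
\begin{theorem}\label{thm:main}
Suppose {\rm(D1)--(D4)} for all discretizations which occur below.
\begin{itemize}
\item[\rm(i)] The estimator is reliable, i.e., $\norm{\nabla(u-U)}{\Omega}\le C_{\rm rel}\,\eta$.
\item[\rm(ii)] The estimator depends only on the size function: For any two discretizations with $h_\circ\le Mh_\bullet$, it holds that $\eta_\circ\le C(M)\,\eta_\bullet$.
\item[\rm(iii)] For every $\cS\in\mathbb S_\sigma$, there is a size function such that every discretization for it satisfies $\#\TT\lesssim\#\cS$ and $\eta\lesssim\err(\cS)$.
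\item[\rm(iv)] For $0<\theta\le1$, Algorithm~\ref{alg} converges linearly: There are $C_{\rm lin}>0$ and $0<q_{\rm lin}<1$ with
\begin{equation}\label{eq:linear}
 \eta_{\ell+n}\le C_{\rm lin}\,q_{\rm lin}^n\,\eta_\ell\qquad\text{for all }\ell,n\ge0.
\end{equation}
\item[\rm(v)] For $0<\theta<1$, Algorithm~\ref{alg} is instance optimal: There is $C_{\rm opt}>0$ such that, for all $\ell\ge0$ and all $\cS\in\mathbb S_\sigma$,
\begin{equation}\label{eq:optimal}
 C_{\rm opt}\,(\#\TT_0+\#\cS)\le\#\TT_\ell\quad\Longrightarrow\quad\norm{\nabla(u-U_\ell)}{\Omega}+\eta_\ell\le\err(\cS).
\end{equation}
The same holds if $\#\cS$ and $\err(\cS)$ are replaced by $\#\TT_\bullet$ and $\eta_\bullet$ of an arbitrary discretization.
\end{itemize}
All constants depend only on $\Omega$, $\LL$, $\PP$, $\kappa$, and, where these occur, on $\sigma$, $q$, $\theta$, $C_{\rm min}$, and $M$. They are independent of $f$, of $h_0$, and of the choices made by the generator.
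\end{theorem}

We say that the rate $s>0$ is \emph{possible} if, for all sufficiently large $n$, there is $\cS_n\in\mathbb S_\sigma$ with $\#\cS_n\le n$ and $\sup_nn^s\err(\cS_n)<\infty$. The next result shows that all possible rates are attained, even if the elements of all previous meshes are counted.

\begin{corollary}
If $0<\theta<1$ and the rate $s$ is possible, then $\sup_\ell\big(\sum_{j=0}^\ell\#\TT_j\big)^s\eta_\ell<\infty$.
\end{corollary}
\begin{proof}
If $\#\TT_\ell$ is large, apply \eqref{eq:optimal} with $n=\lfloor\#\TT_\ell/(2C_{\rm opt})\rfloor$. Otherwise, use $\eta_\ell\lesssim\eta_0$. This gives $\#\TT_\ell\le C\eta_\ell^{-1/s}$ for all $\ell$ with $\eta_\ell>0$. By \eqref{eq:linear}, it holds that $\sum_{j\le\ell}\eta_j^{-1/s}\lesssim\eta_\ell^{-1/s}$.
\end{proof}

%==========================================================
\section{Finite element and hierarchical setting}\label{sec:examples}

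\subsection{Lagrange elements on unstructured meshes}\label{sec:lagrange}
Let $\PP=\mathbb P_p$. Given $h$, let $\TT\in\mathbb S_\sigma$ be any triangulation with barycenters $x_T$ and
\begin{equation}\label{eq:mesher}
 \sigma^{-1}h_T\le\diam T\le h_T/16\qquad\text{for all }T\in\TT.
\end{equation}
Let $\XX$ be the space of continuous piecewise polynomials of degree $p$ with zero trace, and let $D_T$ be the interior of the union of all elements which touch $T$.

Condition \eqref{eq:mesher} is the specification passed to the mesh generator. It can be met for all $h$ once $\sigma$ is large enough. For instance, start from a suitably labelled triangulation and bisect elements $T$ as long as they violate the upper bound. Each element $T'$ created in this process, including the closure, satisfies $\diam T+\dist(T,T')\lesssim\diam T'$ by \cite[Section~5]{stevenson08}. Hence, $h_{T'}\lesssim\diam T'$.

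\subsection{Hierarchical B-splines}\label{sec:splines}
Let $\Omega=(0,1)^d$ and $\PP=\mathbb Q_p$. We use the hierarchical splines of \cite[Section~3]{ghp} of degree $p$ in each variable, with fixed but arbitrary initial knot vectors. New knots are simple, so that the splines are $C^{p-1}$ if the initial interior knots are simple. Let $x_T$ be the center of a cell $T$, and let $c_1>0$ be a small constant which depends only on $d$ and $p$.

Given $h$, start from the initial tensor mesh and dyadically bisect cells $T$ as long as $2^{-{\rm level}(T)}>c_1h(x_T)$. Let $\TT$ be the resulting mesh, and let $\XX$ be the space of hierarchical splines on $\TT$ with zero trace. Let $D_T$ be any open connected set with $\Omega(x_T,h_T/16)\subseteq D_T\subseteq\Omega(x_T,h_T/8)$.

\subsection{Main result}
In both settings, the classical residual indicators read
\[
 \eta^\res(T)^2:=(\diam T)^2\norm{f-\LL U}{T}^2+\diam T\,\norm{[A\nabla U\cdot\nu]}{\partial T\cap\Omega}^2 .
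\]

\begin{theorem}\label{thm:examples}
\begin{itemize}
\item[\rm(i)] The discretizations of Sections~\ref{sec:lagrange} and~\ref{sec:splines} satisfy {\rm(D1)--(D4)} with $\kappa$ independent of $h$. Hence, Theorem~\ref{thm:main} applies to both.
\item[\rm(ii)] For Lagrange elements with $p=1$, Theorem~\ref{thm:main} remains valid with $\eta^\res$ instead of $\eta$. Moreover, for every $\cS\in\mathbb S_\sigma$, the quantity $\err(\cS)$ is bounded by a multiple of the residual estimator on $\cS$.
\item[\rm(iii)] Let $\Omega=(0,1)^d$ and $\PP=\mathbb Q_p$. If the rate $s$ is possible, then $u$ belongs to the approximation class $\mathbb A_s$ of \cite[Section~2]{ghp}. Consequently, for sufficiently small $\theta$, the adaptive IGAFEM of \cite{ghp} converges with rate $s$.
\end{itemize}
\end{theorem}

By efficiency of the residual estimator, (ii) shows that, for linear elements, \eqref{eq:optimal} also holds with the classical total error in place of $\err(\cS)$. Since $\mathbb P_p\subset\mathbb Q_p$, the competitors of the splines in (i) and (iii) include the Lagrange elements of degree $p$ on all shape-regular triangulations.

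\begin{remark}\label{rem:osc}
For higher degrees, the patches in \eqref{eq:osc} cannot be replaced by elements. Let $\Omega=(0,1)^2$, $\LL=-\Delta$, $p=q=3$, and
\[
 u(x)=\big(\max\{x_1-\tfrac12,0\}^2-\tfrac14x_1\big)\,x_2(1-x_2).
\]
On a triangulation which resolves the line $x_1=\frac12$, the choice $V=u$ has no error and no elementwise oscillations. However, $u$ is not a $C^2$-spline, so that the error of cubic $C^2$-splines is positive on every mesh. Theorem~\ref{thm:main}{\rm(iii)} shows that any loss caused by smoothness is accounted for by the patchwise oscillations.
\end{remark}

%==========================================================
\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For open $D\subseteq\Omega$ and $r>0$, we define the local approximation error
\[
 \beta(D,r)^2:=\min_{P\in\PP}\Big(\norm{\nabla(u-P)}{D}^2+r^2\norm{\LL_0(u-P)}{D}^2\Big).
\]
It is finite, since $\LL_0u=f-\KK u\in L^2(\Omega)$, and it increases with $D$ and $r$. For an element $T$ of a discretization, we set $\beta(T):=\beta(D_T,h_T)$ and
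\[
 \omega_T(v)^2:=\min_{\xi\in\R^d}\norm{\nabla v-\xi}{D_T}^2+h_T^2\norm{v}{H^1(D_T)}^2,\qquad\omega_\cA(v)^2:=\sum_{T\in\cA}\omega_T(v)^2.
\]
Bounded overlap gives $\omega_\TT(v)\lesssim\norm{\nabla v}{\Omega}$ for $v\in H_0^1(\Omega)$.

\subsection{Boundary values and local regularity}
We fix a decomposition of $\partial\Omega$ into finitely many closed $(d-1)$-simplices, called boundary facets.

\begin{lemma}\label{lem:boundary}
There is $K\ge2$ with the following property. Let $x\in\overline\Omega$, $0<K\varrho\le\diam\Omega$, $v\in H_0^1(\Omega)$, and $P\in\PP$. Then there is $\widetilde P\in\PP$ which vanishes on all boundary facets that meet $B(x,\varrho)$ and satisfies
\[
 \norm{\nabla(P-\widetilde P)}{B(x,K\varrho)}\lesssim\norm{\nabla(v-P)}{\Omega(x,K\varrho)}.
\]
\end{lemma}
\begin{proof}
Let $F_1,\dots,F_m$ be these facets. We may assume $m\ge1$. If $K$ is large, then $\varrho$ is so small that the $F_i$ have a common point, by compactness. Hoffman's bound \cite{hoffman} states that $\dist(x,\bigcap_iF_i)\lesssim\max_i\dist(x,F_i)$. Hence, there is a common point $z$ with $|z-x|\lesssim\varrho$. The sets $F_i':=z+\varrho\,(F_i-z)/\diam\Omega$ lie in $F_i\cap\overline{B(z,\varrho)}$. For large $K$, the scaled trace and Poincar\'e inequalities in Lipschitz charts and $v|_{\partial\Omega}=0$ provide $\xi\in\R$ with
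\[
 \sum_i\norm{P+\xi}{F_i'}=\sum_i\norm{v-P-\xi}{F_i'}\lesssim\varrho^{1/2}\norm{\nabla(v-P)}{\Omega(x,K\varrho)}.
\]
The change of variables $y\mapsto(y-z)/\varrho$ preserves $\PP$. It maps $F_i'$ to a translate of $F_i/\diam\Omega$ in the unit ball, within a fixed hyperplane $H_i$ through the origin. On $\PP$, the $L^2$-norm over this translate is uniformly equivalent to that over $H_i\cap B(0,1)$. On a finite-dimensional space, each seminorm is equivalent to the distance from its kernel. Since there are only finitely many families of facets, we find $\widetilde P\in\PP$ which vanishes on all $F_i$ and satisfies $\norm{\nabla(P-\widetilde P)}{B(x,K\varrho)}\lesssim\varrho^{-1/2}\sum_i\norm{P+\xi}{F_i'}$.
\end{proof}

\begin{lemma}\label{lem:regularity}
Let $x\in\overline\Omega$ and $0<32r\le\varrho\le\diam\Omega$. Suppose that $w\in H^1(\Omega)$ has zero trace on $\partial\Omega\cap B(x,\varrho)$ and that $\LL_0w\in L^2(\Omega(x,\varrho))$. Let $x_i\in\overline\Omega\cap B(x,\varrho/32)$ be such that each point lies in at most $\Lambda$ of the balls $B(x_i,r)$. Then
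\[
 \sum_i\min_{\xi\in\R^d}\norm{\nabla w-\xi}{\Omega(x_i,r)}^2\lesssim\Lambda\,\frac r\varrho\,\Big(\norm{\nabla w}{\Omega(x,\varrho)}^2+\varrho^2\norm{\LL_0w}{\Omega(x,\varrho)}^2\Big).
\]
\end{lemma}
\begin{proof}
\textbf{Step 1:} Let $v\in H_0^1(\Omega)$ with $\LL_0v\in L^2(\Omega)$. We extend $v$ by zero and set $v_t:=v(\cdot-t)$. Following \cite{savare}, we show that
\begin{equation}\label{eq:savare}
 \norm{\nabla(v_t-v)}{\R^d}^2\lesssim|t|\,\norm{\nabla v}{\Omega}\big(\norm{\nabla v}{\Omega}+\norm{\LL_0v}{\Omega}\big)\qquad\text{for all }t\in\R^d.
\end{equation}
Only small $t$ need to be considered. By a fixed smooth partition of unity, we may assume that $v_t\in H_0^1(\Omega)$ for all small $t$ in an open cone. For such $t$, symmetry of $A$ gives
\[
 (A\nabla(v_t-v),\nabla(v_t-v))=(A\nabla v_t,\nabla v_t)-(A\nabla v,\nabla v)-2(\LL_0v,v_t-v).
\]
Since $A$ is Lipschitz and $\norm{v_t-v}{\R^d}\le|t|\norm{\nabla v}{\Omega}$, this proves \eqref{eq:savare} in the cone. Every other small $t$ is the difference of two vectors in the cone of length $\lesssim|t|$.

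\textbf{Step 2:} If $B(x,\varrho/2)\subseteq\Omega$, we subtract from $w$ its mean over this ball. Otherwise, the zero extension of $w$ vanishes on a ball of radius $\simeq\varrho$ in $B(x,\varrho)$. In both cases, $\norm{w}{\Omega(x,\varrho/2)}\lesssim\varrho\norm{\nabla w}{\Omega(x,\varrho)}$. Let $v:=\chi w$, where $\chi$ is a standard smooth cut-off function which is supported in $B(x,\varrho/4)$ and equals one on $B(x,\varrho/8)$. Then $v\in H_0^1(\Omega)$, and the product rule gives
\[
 \norm{\nabla v}{\Omega}+\varrho\norm{\LL_0v}{\Omega}\lesssim\norm{\nabla w}{\Omega(x,\varrho)}+\varrho\norm{\LL_0w}{\Omega(x,\varrho)}.
\]
With $\xi$ the mean of $\nabla v$ over $B(x_i,r)$, the $i$-th term of the sum is bounded by a multiple of $r^{-d}\int_{|t|<2r}\norm{\nabla(v_t-v)}{B(x_i,r)}^2\,dt$. We sum over $i$ and apply \eqref{eq:savare}.
\end{proof}

\subsection{Splitting of the residual and reliability}
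We consider one discretization and write $e:=u-U$.

\begin{proposition}\label{prop:split}
There are functionals $\rho_T\in H^{-1}(\Omega)$ and numbers $m(T)\ge0$ with $m(\TT)\lesssim\eta$ such that
\begin{equation}\label{eq:split}
 \LL e=\sum_{T\in\TT}\rho_T,\qquad\rho_T|_\XX=0,\qquad|\rho_T(v)|\le m(T)\min_{P\in\PP}\norm{\nabla(v-P)}{D_T}\le m(T)\,\omega_T(v).
\end{equation}
Moreover, it holds that
\begin{equation}\label{eq:equivalent}
 |\eta(T)-\beta(T)|\lesssim\omega_T(e)\qquad\text{and}\qquad\norm{\nabla e}{\Omega}\lesssim\eta\simeq\beta(\TT).
\end{equation}
\end{proposition}
\begin{proof}
We divide the functions $\max\{0,1-2\dist(\cdot,T)/(\kappa h_T)\}$ by their sum. This gives a partition of unity $(\varphi_T)_{T\in\TT}$ on $\Omega$ with $\varphi_T=0$ on $\Omega\setminus D_T$ and $|\nabla\varphi_T|\lesssim h_T^{-1}$. Let $P_T$ be a minimizer in \eqref{eq:eta}. For $v\in H_0^1(\Omega)$, integration by parts shows that
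\[
 a(e,\varphi_Tv)=(f-\KK U-\LL_0P_T,\varphi_Tv)-(A\nabla(U-P_T),\nabla(\varphi_Tv)).
\]
Summation gives $a(e,v)=(G,v)-(F,\nabla v)$, where
\[
 F:=\sum_T\varphi_TA\nabla(U-P_T),\qquad G:=\sum_T\big(\varphi_T(f-\KK U-\LL_0P_T)-A\nabla(U-P_T)\cdot\nabla\varphi_T\big).
\]
We define
\[
 \rho_T(v):=\int_TG\,(v-Jv)-F\cdot\nabla(v-Jv)\,dx,\qquad m(T):=\kappa^{-1}\big(\norm{F}{T}+h_T\norm{G}{T}\big).
\]
Bounded overlap and \eqref{eq:comparable} give $m(\TT)\lesssim\eta$. Galerkin orthogonality and (D3) give \eqref{eq:split}. In particular, $\norm{\nabla e}{\Omega}^2\lesssim a(e,e)\lesssim\eta\,\norm{\nabla e}{\Omega}$, which is Theorem~\ref{thm:main}(i).

The numbers $\eta(T)$ and $\beta(T)$ are the $L^2(D_T)$-distances of $(\nabla U,h_T(f-\KK U))$ and $(\nabla u,h_T(f-\KK u))$ from the subspace $\{(\nabla P,h_T\LL_0P):P\in\PP\}$. Their difference is thus bounded by the distance of $(\nabla e,-h_T\KK e)$ from this subspace. Let $P$ be affine with $\nabla P$ equal to the mean of $\nabla e$ over $D_T$. Since $|\LL_0P|\lesssim|\nabla P|$, the latter distance is $\lesssim\omega_T(e)$. Hence, $|\eta-\beta(\TT)|\lesssim\norm{\nabla e}{\Omega}$. It remains to use reliability and C\'ea's lemma, which gives $\norm{\nabla e}{\Omega}\lesssim\norm{\nabla(u-Ju)}{\Omega}\lesssim\beta(\TT)$.
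\end{proof}

\subsection{Comparison of unrelated meshes}
Let $g$ be a size function. We call $Z\subset\overline\Omega$ \emph{separated} if the balls $B(z,g(z)/8)$, $z\in Z$, are pairwise disjoint. The quantity
\[
 E(g)^2:=\sup_{Z\text{ separated}}\ \sum_{z\in Z}\beta\big(\Omega(z,g(z)),g(z)\big)^2
\]
does not refer to any mesh. For each discretization for $h$, it holds that
\begin{equation}\label{eq:Elower}
 E(\kappa h/2)\lesssim\beta(\TT).
\end{equation}
Indeed, let $g=\kappa h/2$ and $z\in T$. Then $g(z)\le\kappa h_T$, so that $\beta(\Omega(z,g(z)),g(z))\le\beta(T)$ by (D2). Moreover, $T$ contains only a bounded number of points of a separated set.

For the converse estimate, consider a countable family $(D_i,r_i)_i$ of nonempty, open, connected sets $D_i\subseteq\Omega$ with $\diam D_i\le r_i\le\diam\Omega$. We call it \emph{$\Lambda$-sparse} if, for each $r>0$, each ball of radius $r$ meets at most $\Lambda$ of the sets $D_i$ with $r/2<r_i\le r$. Sets of different scales may overlap arbitrarily. By \eqref{eq:packing}, the family $(D_T,h_T)_{T\in\TT}$ of a discretization is $\Lambda$-sparse with $\Lambda\lesssim1$.

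\begin{proposition}\label{prop:compare}
There is $\mu=\mu(d,p)>0$ with the following property. If $(D_i,r_i)_i$ is $\Lambda$-sparse, $\lambda\ge1$, and $r_i\le\lambda\inf_{D_i}g$ for all $i$, then
\[
 \sum_i\beta(D_i,r_i)^2\lesssim\Lambda\,\lambda^{\mu}\,E(g)^2.
\]
\end{proposition}
\begin{proof}
Let $Z$ be a maximal separated set. By maximality and the Lipschitz property of $g$, the balls $B_z:=B(z,g(z)/3)$ cover $\overline\Omega$, and $g\simeq g(z)$ on $B_z\cap\overline\Omega$. Let $\beta_z:=\beta(\Omega(z,g(z)),g(z))$ with minimizer $P_z$. For each $i$, choose $x_i\in D_i$ and $z(i)\in Z$ with $x_i\in B_{z(i)}$. We call $i$ \emph{small} if $r_i\le g(z(i))/(128K)$ and \emph{large} otherwise.

\textbf{Step 1:} We treat the small indices with $z(i)=z$ for a fixed $z$. Let $\varrho:=g(z)/(2K)$. A bounded number of balls $B(x,\varrho/32)$ with $x\in B_z\cap\overline\Omega$ cover $B_z\cap\overline\Omega$. It therefore suffices to consider those $i$ for which $x_i$ lies in one of these balls. Note that $B(x,K\varrho)\subseteq B(z,g(z))$. Let $\widetilde P$ be the polynomial of Lemma~\ref{lem:boundary} for $v=u$ and $P=P_z$. Then $w:=u-\widetilde P$ has zero trace on $\partial\Omega\cap B(x,\varrho)$, and \eqref{eq:inverse} shows that
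\[
 \norm{\nabla w}{\Omega(x,\varrho)}+\varrho\norm{\LL_0w}{\Omega(x,\varrho)}\lesssim\beta_z.
\]
Let $r=2^{-j}$ and $r/2<r_i\le r$, so that $32r\le\varrho$. In the definition of $\beta$, we choose $\widetilde P$ plus an affine function whose gradient is the mean of $\nabla w$ over $\Omega(x_i,r)\supseteq D_i$. This gives
\[
 \beta(D_i,r_i)\lesssim\min_{\xi\in\R^d}\norm{\nabla w-\xi}{\Omega(x_i,r)}+r\norm{\LL_0w}{\Omega(x_i,r)}+r\norm{\nabla w}{\Omega(x_i,r)}.
\]
Each point lies in at most $\Lambda$ of these balls $B(x_i,r)$. By Lemma~\ref{lem:regularity}, the indices of scale $r$ contribute at most a multiple of $\Lambda(r/\varrho)\beta_z^2$. Summing the geometric series over $j$ and then summing over $z$, we obtain the bound $\Lambda E(g)^2$ for all small indices.

\textbf{Step 2:} Let $i$ be large, and let $Z_i:=\{z\in Z:B_z\cap D_i\ne\emptyset\}$. On $D_i$, we have $r_i/\lambda\le g\le g(x_i)+r_i\lesssim r_i$. Hence, $r_i/\lambda\lesssim g(z)\lesssim r_i$ for $z\in Z_i$, and $\#Z_i\lesssim\lambda^d$. Suppose that $B_z$ and $B_{z'}$ have a common point in $D_i$. Then $\Omega(z,g(z))\cap\Omega(z',g(z'))$ contains a ball of radius $\gtrsim r_i/\lambda$, on which the $L^2$-norm of $\nabla(P_z-P_{z'})$ is at most $\beta_z+\beta_{z'}$. Since this is a polynomial of degree at most $dp$, we infer that
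\[
 \norm{\nabla(P_z-P_{z'})}{B(x_i,r_i)}\lesssim\lambda^{dp+d/2}(\beta_z+\beta_{z'}).
\]
As $D_i$ is connected, each $z\in Z_i$ is linked to $z(i)$ by a chain of such pairs in $Z_i$. We choose $P=P_{z(i)}$ and write $u-P=(u-P_z)+(P_z-P)$ on $D_i\cap B_z$. With \eqref{eq:inverse} and $r_i\lesssim\lambda g(z)$, this gives
\[
 \beta(D_i,r_i)^2\lesssim\lambda^{\mu-1}\sum_{z\in Z_i}\beta_z^2
\]
for some $\mu=\mu(d,p)\ge1$. Finally, $z\in Z_i$ requires $g(z)\lesssim r_i\lesssim\lambda g(z)$ and $D_i\cap B_z\neq\emptyset$. By sparsity, this happens for at most a multiple of $\Lambda(1+\log\lambda)\le\Lambda\lambda$ large indices $i$. Summation concludes the proof.
\end{proof}

Theorem~\ref{thm:main}(ii) follows. With $g=\kappa h_\bullet/2$, Proposition~\ref{prop:compare} and \eqref{eq:comparable}, \eqref{eq:equivalent}, \eqref{eq:Elower} give
\[
 \eta_\circ\simeq\beta_\circ(\TT_\circ)\lesssim E(g)\lesssim\beta_\bullet(\TT_\bullet)\simeq\eta_\bullet.
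\]

\subsection{Arbitrary shape-regular triangulations}
\begin{proposition}\label{prop:rigid}
For each $\cS\in\mathbb S_\sigma$, there is a size function $g$ with $N(g)\lesssim\#\cS$ and $E(g)\lesssim\err(\cS)$.
\end{proposition}
\begin{proof}
Let $V$ be as in \eqref{eq:osc}. We set $f_S:=f-\LL V_S$ and $\zeta(S):=\norm{u-V}{H^1(S)}+\osc(V,S)$. Since $\Omega$ is Lipschitz, the simplices around a vertex are connected through common facets. In particular, touching simplices have comparable size.

\textbf{Step 1:} We show that
\begin{equation}\label{eq:bubble}
 h_S\norm{f_S}{\Omega_S}\lesssim\zeta(S).
\end{equation}
Let $Q$ be the minimizer in \eqref{eq:osc}, and let $\varphi$ be the product of $Q$ and the element bubble function of $S$. Then
\[
 \norm{Q}{S}^2\lesssim(Q,\varphi)=a(u-V,\varphi)-(f_S-Q,\varphi)\lesssim h_S^{-1}\zeta(S)\norm{Q}{S}.
\]
Since $Q$ is a polynomial, $\norm{Q}{\Omega_S}\lesssim\norm{Q}{S}$, and \eqref{eq:bubble} follows.

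\textbf{Step 2:} Let $B$ be the unit ball with coordinates $(y',t)$ and $B^+:=B\cap\{t>0\}$. Let $\widehat a$ be a form on $B^+$ of the same type as $a$. We suppose fixed bounds for $\widehat A$ in $W^{1,\infty}$ and for $\widehat A^{-1},\widehat b,\widehat c$ in $L^\infty$, but no coercivity. We claim that all $W\in\mathbb P_{dp}$ which vanish on $\{t=0\}$ satisfy
\begin{equation}\label{eq:cauchy}
 \norm{W}{H^1(B^+)}\lesssim\sup\big\{\widehat a(W,\varphi):\ \varphi\in H_0^1(B),\ \norm{\nabla\varphi}{B}=1\big\}.
\end{equation}
Otherwise, we take a sequence of normalized counterexamples and pass to the limit, uniformly in $\widehat A$ and weakly-$*$ in $\widehat b,\widehat c$. This gives a form $\widehat a$ and a polynomial $W\ne0$ with $\widehat a(W,\varphi)=0$ for all $\varphi\in H_0^1(B)$. Hence, $\widehat\LL W=0$ in $B^+$, and the conormal derivative of $W$ vanishes on $B\cap\{t=0\}$. Write $W=t^nW_0$ with $n\ge1$ and $W_0(\cdot,0)\not\equiv0$. On $\{t=0\}$, the conormal derivative is $\widehat A_{dd}\,\partial_tW$, so that $n\ge2$. Then
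\[
 \widehat\LL W=-n(n-1)\widehat A_{dd}\,t^{n-2}W_0+O(t^{n-1})
\]
does not vanish near points $(y',0)\in B$ with $W_0(y',0)\ne0$. This contradiction proves \eqref{eq:cauchy}.

\textbf{Step 3:} Let $S,S'\in\cS$ share a facet. Some ball $B'$ of radius $\simeq h_S$ around the barycenter of this facet lies in $S\cup S'$. The function $V-V_S$ vanishes on $S$. On $S'$, it is the polynomial $V_{S'}-V_S$, which vanishes on the facet. For $\varphi\in H_0^1(B')$, \eqref{eq:bubble} gives
\[
 a(V-V_S,\varphi)=a(V-u,\varphi)+(f_S,\varphi)\lesssim\big(\zeta(S)+\zeta(S')\big)\norm{\nabla\varphi}{B'}.
\]
Mapping $B'$ to $B$ by a similarity preserves the bounds of Step~2, since $h_S\le\diam\Omega$. Thus, \eqref{eq:cauchy} and equivalence of norms for polynomials show that
\begin{equation}\label{eq:rigid}
 \norm{V_{S'}-V_S}{H^1(\Omega_S)}\lesssim\zeta(S)+\zeta(S').
\end{equation}

\textbf{Step 4:} For a vertex $z$ with hat function $\phi_z$, let $\Omega_z:=\{x\in\Omega:\phi_z(x)>0\}$ and $h_z:=\diam\Omega_z$. Fix $S\ni z$. We apply \eqref{eq:rigid} along chains of simplices around $z$ and use $\LL_0(u-V_S)=f_S-\KK(u-V_S)$. This gives
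\[
 \beta(\Omega_z,h_z)\lesssim\norm{u-V_S}{H^1(\Omega_z)}+h_z\norm{f_S}{\Omega_z}\lesssim\sum_{S'\ni z}\zeta(S').
\]
Define $g:=c_2\sum_zh_z\phi_z$. Then $g\simeq c_2h_S$ on each $S$ and $|\nabla g|\lesssim c_2$. Hence, for small $c_2\simeq1$, $g$ is a size function with $N(g)\simeq\#\cS$. For each $x\in\overline\Omega$, there is a vertex $z$ with $\phi_z(x)\ge1/(d+1)$, and $\phi_z$ has Lipschitz constant $\lesssim h_z^{-1}$ on $\overline\Omega$. For small $c_2$, it follows that $\Omega(x,g(x))\subseteq\Omega_z$ and $h_z\lesssim g(x)\le h_z$. Each vertex is assigned in this way to a bounded number of points of a separated set. Therefore,
\[
 E(g)^2\lesssim\sum_z\beta(\Omega_z,h_z)^2\lesssim\zeta(\cS)^2\lesssim\norm{\nabla(u-V)}{\Omega}^2+\osc(V,\cS)^2.
\]
Since $g$ does not depend on $V$, this concludes the proof.
\end{proof}

By Proposition~\ref{prop:compare}, every discretization for this $g$ satisfies $\eta\simeq\beta(\TT)\lesssim E(g)$. Together with $\#\TT\simeq N(g)$, this proves Theorem~\ref{thm:main}(iii).

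\subsection{Localization of the indicators}
In general, $\eta(T)$ is not bounded by $\beta(T)$, because the Galerkin error is polluted from the whole domain. We now show that this effect is weak. We call a family $(\rho_T)_T$ in $H^{-1}(\Omega)$ \emph{local with weights $m(T)$} if $|\rho_T(v)|\le m(T)\omega_T(v)$ for all $v\in H_0^1(\Omega)$. Then $\rho_\cA:=\sum_{T\in\cA}\rho_T$ satisfies
\begin{equation}\label{eq:rhoA}
 |\rho_\cA(v)|\le m(\cA)\,\omega_\cA(v)\lesssim m(\cA)\norm{\nabla v}{\Omega}.
\end{equation}

\begin{lemma}\label{lem:far}
There is a function $\delta(R)$, independent of the discretization, with $\delta(R)\to0$ as $R\to\infty$ and the following property. If $\cI,\cF\subseteq\TT$ with $\Pi^R(\cI)\cap\cF=\emptyset$, and if $(\rho_T)_{T\in\cF}$ is local with weights $m(T)$, then
\[
 \omega_\cI(\LL^{-1}\rho_\cF)\le\delta(R)\,m(\cF).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:rhoA}, we may assume $R\ge256$. It suffices to prove that
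\begin{equation}\label{eq:bilinear}
 |\tau_\cI(\LL^{-1}\rho_\cF)|\le\delta(R)\,n(\cI)\,m(\cF)
\end{equation}
for all local families $(\tau_T)_{T\in\cI}$ with weights $n(T)$. Indeed, with $w=\LL^{-1}\rho_\cF$, we can then choose $\tau_T$ as the product with $w$ in the semi-inner product which induces $\omega_T$, and $n(T)=\omega_T(w)$.

\textbf{Step 1:} We prove \eqref{eq:bilinear} for $\LL_0$ instead of $\LL$. Let $\cF^j$ and $\cI^j$ consist of the respective elements with $2^{-j-1}<h_T\le2^{-j}$. Let $j\le k$, $T\in\cF^j$, $T'\in\cI^k$, and $t:=|x_T-x_{T'}|$. Then $t>R\min\{h_T,h_{T'}\}>R\,2^{-k-1}$ and $h_T\le\min\{h_T,h_{T'}\}+t\le2t$. Hence,
\[
 \dist(x_{T'},D_T)\ge t-h_T/4\ge t/2\ge\varrho:=\tfrac18\max\{2^{-j},R\,2^{-k}\}.
\]
Thus, $w:=\LL_0^{-1}\rho_{\cF^j}$ satisfies $\LL_0w=0$ in $\Omega(x_{T'},\varrho)$ for all $T'\in\cI^k$. Among these points $x_{T'}$, we select a maximal subset with mutual distances at least $\varrho/32$. The balls of radius $\varrho$ around the selected points have bounded overlap. We apply Lemma~\ref{lem:regularity} in each of them, with $r=2^{-k}$. Since $\varrho\le\diam\Omega$, we obtain that
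\[
 \omega_{\cI^k}(w)^2\lesssim\big(2^{-k}/\varrho+2^{-2k}\big)\norm{\nabla w}{\Omega}^2\lesssim\min\{2^{j-k},R^{-1}\}\,m(\cF^j)^2.
\]
The form $(\tau,\rho)\mapsto\tau(\LL_0^{-1}\rho)$ is symmetric, so that the roles of $\cI$ and $\cF$ can be exchanged if $j>k$. Hence, for all $j,k$,
\[
 |\tau_{\cI^k}(\LL_0^{-1}\rho_{\cF^j})|\lesssim\min\{2^{-|j-k|},R^{-1}\}^{1/2}\,n(\cI^k)\,m(\cF^j).
\]
Summation and Young's convolution inequality give \eqref{eq:bilinear} for $\LL_0$, with $\delta(R)\lesssim R^{-1/2}\log R$.

\textbf{Step 2:} The operator $\mathcal C:=\LL^{-1}-\LL_0^{-1}=-\LL_0^{-1}\KK\LL^{-1}$ is compact from $H^{-1}(\Omega)$ to $H_0^1(\Omega)$, because $\KK$ maps into $L^2(\Omega)$. So is its transpose $\mathcal C'$. Any two elements with $h_T\ge\diam\Omega/R$ are $R$-near. Hence, one of the sets $\cI$ and $\cF$, say $\cA$, contains only elements with $h_T<\diam\Omega/R$. For $v\in C_c^\infty(\Omega)$, this implies $\omega_\cA(v)\lesssim R^{-1}\norm{v}{C^2(\overline\Omega)}$. Moreover, $\omega_\cA(v)\lesssim\norm{\nabla v}{\Omega}$ on $H_0^1(\Omega)$. By density, $\omega_\cA(v)\to0$ as $R\to\infty$, uniformly on compact subsets of $H_0^1(\Omega)$ and uniformly in the discretization. Now use \eqref{eq:rhoA} and
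\[
 |\tau_\cI(\mathcal C\rho_\cF)|\le\min\big\{n(\cI)\,\omega_\cI(\mathcal C\rho_\cF),\ m(\cF)\,\omega_\cF(\mathcal C'\tau_\cI)\big\}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
For each $\eps>0$, there are $R_\eps\ge1$ and $C_\eps>0$ such that every discretization satisfies
\begin{equation}\label{eq:local}
 \eta(\cA)\le C_\eps\,\beta\big(\Pi^{R_\eps}(\cA)\big)+\eps\,\eta\qquad\text{for all }\cA\subseteq\TT.
\end{equation}
\end{proposition}
\begin{proof}
Let $\rho_T$ and $m(T)$ be as in Proposition~\ref{prop:split}. Given $R\ge1$ and $n\in\N$, let $\cA_0:=\cA$ and $\cA_{i+1}:=\Pi^R(\cA_i)$. The layers $\cA_{i+1}\setminus\cA_i$ are pairwise disjoint. Hence, there is $0\le i<n$ such that $\cZ:=\cA_{i+1}\setminus\cA_i$ satisfies $m(\cZ)\lesssim n^{-1/2}\eta$. With $\cI:=\cA_i\supseteq\cA$ and $\cF:=\TT\setminus\cA_{i+1}$, we split
\[
 e=w_\cI+w_\cZ+w_\cF,\qquad\text{where}\quad w_\cB:=\LL^{-1}\rho_\cB.
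\]
By \eqref{eq:rhoA} and Lemma~\ref{lem:far}, it holds that
\begin{equation}\label{eq:remainder}
 \omega_\cI(w_\cZ+w_\cF)\lesssim\gamma\,\eta,\qquad\text{where}\quad\gamma:=n^{-1/2}+\delta(R).
\end{equation}
Since $\rho_\cI$ vanishes on $\XX$, we have $\rho_\cI(e)=\rho_\cI(u)$, and \eqref{eq:split} gives $|\rho_\cI(u)|\lesssim\eta\,\beta(\cI)$. Coercivity therefore yields
\[
 \norm{\nabla w_\cI}{\Omega}^2\lesssim a(w_\cI,w_\cI)=\rho_\cI(w_\cI)=\rho_\cI(u)-\rho_\cI(w_\cZ+w_\cF)\lesssim\eta\,\beta(\cI)+\gamma\,\eta^2.
\]
With \eqref{eq:equivalent} and \eqref{eq:remainder}, we conclude that
\[
 \eta(\cA)\lesssim\beta(\cA)+\omega_\cA(e)\lesssim\beta(\cI)+\big(\eta\,\beta(\cI)\big)^{1/2}+(\gamma^{1/2}+\gamma)\,\eta.
\]
The hidden constant is independent of $R$ and $n$. We choose both large, apply Young's inequality, and note that $\cI\subseteq\Pi^{R_\eps}(\cA)$ with $R_\eps$ depending only on $R$ and $n$.
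\end{proof}

\subsection{Linear convergence \eqref{eq:linear}}
We apply \eqref{eq:local} with $\eps=\sqrt\theta/2$ and write $R=R_\eps$. The marking criterion shows that
\begin{equation}\label{eq:marked}
 \eta_\ell\lesssim\beta_\ell\big(\Pi_\ell^R(\MM_\ell)\big)\qquad\text{for all }\ell.
\end{equation}
We claim that the family of all pairs $(D_T,h_T)$ with $T\in\Pi_\ell^R(\MM_\ell)$, taken over \emph{all} steps $\ell$, is $\Lambda$-sparse with $\Lambda\lesssim1$.

To see this, fix a ball $B(y,r)$. By \eqref{eq:packing}, each step contributes a bounded number of patches which meet this ball and satisfy $r/2<h_T\le r$. If step $\ell$ contributes at all, there is a marked element with point $y_\ell$ such that $s_\ell:=h_\ell(y_\ell)\simeq r$ and $|y_\ell-y|\lesssim r$. For two such steps $\ell<\ell'$, Step~(iv) of Algorithm~\ref{alg} gives
\[
 s_{\ell'}\le h_{\ell+1}(y_{\ell'})\le s_\ell/2+|y_\ell-y_{\ell'}|.
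\]
Hence, $s_{\ell'}\le\frac34s_\ell$ or $|y_\ell-y_{\ell'}|\ge s_\ell/4$. The points $(y_\ell,s_\ell)\in\R^{d+1}$ thus have mutual distances $\gtrsim r$ and lie in a ball of radius $\simeq r$. Their number is bounded, which proves the claim.

Fix $L$ and set $g:=\kappa h_L/2$. For $\ell\ge L$, we have $h_\ell\le h_L$ and hence $h_T\lesssim\inf_{D_T}g$ for all $T\in\TT_\ell$. Thus, \eqref{eq:marked}, Proposition~\ref{prop:compare}, \eqref{eq:Elower}, and \eqref{eq:equivalent} give
\[
 \sum_{\ell\ge L}\eta_\ell^2\le C\,\eta_L^2
\]
with $C>1$ independent of $L$. The tails $\Sigma_L:=\sum_{\ell\ge L}\eta_\ell^2$ therefore satisfy $\Sigma_{L+1}\le(1-C^{-1})\Sigma_L$, and $\eta_{L+n}^2\le\Sigma_{L+n}\le C(1-C^{-1})^n\eta_L^2$. This proves Theorem~\ref{thm:main}(iv).

\subsection{Two counting lemmas}
The first lemma is an analogue of the mesh closure estimate of \cite{bdd}. For size functions, it holds in each single step.

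\begin{lemma}\label{lem:closure}
It holds that $N(h_{\ell+1})\le2^dN(h_\ell)$ and $N(h_{\ell+1})-N(h_\ell)\lesssim\#\MM_\ell$.
\end{lemma}
\begin{proof}
For $T\in\MM_\ell$, let $s:=h_\ell(x_T)$. Then $h_\ell(x)\le s+|x-x_T|$, which shows that $h_{\ell+1}\ge h_\ell/2$. At each $x$ with $h_{\ell+1}(x)=s/2+|x-x_T|$, it also shows that
\[
 h_{\ell+1}(x)^{-d}-h_\ell(x)^{-d}\le(s/2+|x-x_T|)^{-d}-(s+|x-x_T|)^{-d}.
\]
The right-hand side is positive, and its integral over $\R^d$ is finite and independent of $s$. We sum over $T\in\MM_\ell$.
\end{proof}

\begin{lemma}\label{lem:height}
Let $k_0\in\N$ be minimal with $2^{k_0}\ge8\sqrt d$. For each size function $g$, there are numbers $n_k$ with $\sum_{k\ge k_0}n_k\lesssim N(g)$ such that every discretization, for any size function, satisfies
\[
 \#\big\{T\in\TT:\ h_T>2^k\inf\nolimits_{D_T}g\big\}\le n_k\qquad\text{for all }k\ge k_0.
\]
\end{lemma}
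\begin{proof}
We call a half-open dyadic cube $Q$ of side length $s_Q\le\diam\Omega$ \emph{active} if it contains a point $y\in\Omega$ with $g(y)<s_Q$. Then $g\le2s_Q$ on $\Omega(y,s_Q)$, which lies in the concentric cube $3Q$ and has measure $\simeq s_Q^d$. Hence, the number of active cubes is bounded by a multiple of
\[
 \sum_Qs_Q^{-d}\,\big|\{x\in\Omega\cap3Q:\ g(x)\le2s_Q\}\big|\lesssim\int_\Omega\ \sum_{j:\,2^{-j}\ge g(x)/2}2^{jd}\,dx\lesssim N(g).
\]
The \emph{height} of an active cube $Q$ is the largest $i$ such that $Q$ contains an active cube of side length $2^{-i}s_Q$. An active cube of height $i\ge1$ has an active child of height $i-1$.

Let $y\in D_T$ with $g(y)<2^{-k}h_T$, and let $Q\ni y$ be the dyadic cube with $h_T/8<\diam Q\le h_T/4$. Since $2^{k_0-k}s_Q>2^{-k}h_T$, the cube $Q$ is active and has height at least $k-k_0$. It thus contains an active cube $Q_T$ of height exactly $k-k_0$. Every $y'\in Q_T\cap\Omega$ satisfies $|y'-x_T|\le h_T/2$ and hence $h_T\simeq h(y')$. By \eqref{eq:packing}, each cube occurs as $Q_T$ for a bounded number of $T$. We can therefore take $n_k$ as a fixed multiple of the number of active cubes of height $k-k_0$.
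\end{proof}

\subsection{Instance optimality \eqref{eq:optimal}}
Let $0<\theta<1$ and $M\ge1$. We first show, for every size function $g$ and every $\ell$, that
\begin{equation}\label{eq:key}
 E(g)\le M\eta_\ell\quad\Longrightarrow\quad N(h_\ell)\lesssim N(h_0)+N(g).
\end{equation}
Let $\eps:=\sqrt{1-\theta}/2$ and $R:=R_\eps$. With $\mu$ from Proposition~\ref{prop:compare}, set $\alpha:=\mu^{-1}\log_2(1/q_{\rm lin})$ and $k(t):=\lfloor\alpha t\rfloor$. For $0\le j<\ell$ and $t:=\ell-j$, we define
\[
 \cB_j:=\big\{T\in\TT_j:\ h_T>2^{k(t)}\inf\nolimits_{D_T}g\big\},\qquad\cA_j:=\TT_j\setminus\Pi_j^R(\cB_j).
\]
Since nearness is symmetric, $\Pi_j^R(\cA_j)$ does not meet $\cB_j$. Proposition~\ref{prop:compare} with $\lambda=2^{k(t)}$ and linear convergence give
\[
 \beta_j\big(\Pi_j^R(\cA_j)\big)\lesssim2^{k(t)\mu/2}E(g)\lesssim q_{\rm lin}^{-t/2}\,\eta_\ell\lesssim q_{\rm lin}^{t/2}\,\eta_j.
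\]
By \eqref{eq:local}, there is $t_0\simeq1$ such that, for all $t\ge t_0$, we have $k(t)\ge k_0$ and
\[
 \eta_j(\cA_j)^2\le(2\eps)^2\eta_j^2=(1-\theta)\,\eta_j^2.
\]
For these $t$, the set $\Pi_j^R(\cB_j)$ satisfies the marking criterion. The choice of $\MM_j$ and Lemma~\ref{lem:height} therefore show that
\[
 \#\MM_j\le C_{\rm min}\,\#\Pi_j^R(\cB_j)\lesssim\#\cB_j\le n_{k(t)}.
\]
Each integer occurs as $k(t)$ at most $1+1/\alpha$ times, so that $\sum_{0\le j\le\ell-t_0}\#\MM_j\lesssim N(g)$. With Lemma~\ref{lem:closure}, we conclude that
\[
 N(h_\ell)\le2^{dt_0}N\big(h_{\max\{\ell-t_0,0\}}\big)\lesssim N(h_0)+N(g).
\]
This proves \eqref{eq:key}.

Now let $\cS\in\mathbb S_\sigma$ satisfy $\err(\cS)<\norm{\nabla(u-U_\ell)}{\Omega}+\eta_\ell$. By reliability, the size function $g$ of Proposition~\ref{prop:rigid} satisfies $E(g)\lesssim\eta_\ell$ and $N(g)\lesssim\#\cS$. Hence, \eqref{eq:key} and \eqref{eq:comparable} give $\#\TT_\ell\le C(\#\TT_0+\#\cS)$. This is the contrapositive of \eqref{eq:optimal} with $C_{\rm opt}=2C$. If the competitor is a discretization for $h_\bullet$, we take $g=\kappa h_\bullet/2$ and use \eqref{eq:Elower} instead. The proof of Theorem~\ref{thm:main} is complete.\qed

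%==========================================================
\section{Proof of Theorem~\ref{thm:examples}}\label{sec:proof2}

\subsection{Verification of (D1)--(D4) for Lagrange elements}
Shape regularity and \eqref{eq:mesher} give (D1), and (D4) is clear. If $T'$ touches $T$, then $h_{T'}\le h_T+(h_T+h_{T'})/16$, i.e., $h_{T'}\le\frac{17}{15}h_T$. Hence, $\diam D_T\le\frac1{16}(1+\frac{34}{15})h_T\le h_T/4$. Connectedness of $D_T$ and the inclusion in (D2) follow as in the proof of Proposition~\ref{prop:rigid}.

Let $J$ be the Scott--Zhang projector \cite{sz}. It is defined on $H^1(\Omega)$, reproduces $\mathbb P_p$, maps $H_0^1(\Omega)$ onto $\XX$, and satisfies
\[
 \norm{\nabla(w-Jw)}{T}+h_T^{-1}\norm{w-Jw}{T}\lesssim\norm{\nabla w}{D_T}\qquad\text{for all }w\in H^1(\Omega).
\]
The choice $w=v-P$ proves (D3).

\subsection{Verification of (D1)--(D4) for hierarchical splines}
A cell of level $k$ has diameter $\simeq2^{-k}$ and volume $\simeq2^{-kd}$. If $T\in\TT$ has level $k$, then $2^{-k}\le c_1h_T$. If $k\ge1$, the parent of $T$ has been bisected, and the Lipschitz property of $h$ gives $2^{-k}\gtrsim c_1h_T$. For $k=0$, this bound is trivial. Hence, (D1) and (D2) hold if $c_1$ is small.

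Next, we show that $\TT$ is admissible in the sense of \cite[Section~3.4]{ghp}, i.e., the levels of the elements in the support of a hierarchical B-spline differ by at most one. The support of a hierarchical B-spline of level $k$ has diameter at most $\sqrt d\,(p+1)2^{-k}$. It contains an element $T$ of level $k$ and none of lower level. If it contained an element of level at least $k+2$, a cell $T'$ of level $k+1$ in the support would have been bisected. Then
\[
 2^{-k-1}>c_1h(x_{T'})\ge c_1h_T-c_1\sqrt d\,(p+1)2^{-k}\ge2^{-k}\big(1-c_1\sqrt d\,(p+1)\big),
\]
which is false for small $c_1$.

Let $\pi^n(T)$ denote the element patch of order $n$. We use the following results of \cite{ghp} for admissible meshes, with the numbering of the arXiv version.
\begin{itemize}
\item[(a)] The hierarchical B-splines form a basis of a space which contains $\mathbb Q_p$. Those with zero trace form a basis of $\XX$. Those which do not vanish on a given face of the cube have linearly independent restrictions to it (Proposition~3.1 and Corollary~3.2).
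\item[(b)] Each element lies in the support of a bounded number of basis functions, and each such support lies in $\pi^{2(p+1)}(T)$. The levels of touching elements differ by at most one (Proposition~3.3, Remark~3.4, and Lemma~5.3).
\item[(c)] There is a linear projection $J:L^2(\Omega)\to\XX$ with $\norm{Jw}{T}\lesssim\norm{w}{\pi^{2(p+1)}(T)}$ (Lemma~5.9).
\end{itemize}
Property (b) gives (D4). To prove (D3), fix $T\in\TT$, $v\in H_0^1(\Omega)$, and $P\in\mathbb Q_p$. Let $\pi:=\pi^{2(p+1)}(T)$ and $\varrho:=h_T/(16K)$. For small $c_1$, (b) shows that $\pi^{4(p+1)}(T)\subseteq B(x_T,\varrho)$. Lemma~\ref{lem:boundary} provides $\widetilde P\in\mathbb Q_p$ which vanishes on all faces of the cube that meet $B(x_T,\varrho)$. If there is no such face, we add a constant to $\widetilde P$ such that $v-\widetilde P$ has mean zero on this ball. The Friedrichs inequality on $\Omega(x_T,2\varrho)$ or the Poincar\'e inequality gives
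\begin{equation}\label{eq:spline}
 \norm{\nabla(v-\widetilde P)}{\pi}+h_T^{-1}\norm{v-\widetilde P}{\pi}\lesssim\norm{\nabla(v-P)}{D_T}.
\end{equation}
We expand $\widetilde P$ in the hierarchical basis and omit the basis functions with nonzero trace. This defines some $V\in\XX$. An omitted function which does not vanish on $\pi$ is supported in $\pi^{4(p+1)}(T)$. It is therefore nonzero on a face on which $\widetilde P$ vanishes, and its coefficient is zero by (a). Hence, $V=\widetilde P$ on $\pi$. Now $v-Jv=(v-V)-J(v-V)$, so that (c), the inverse estimate on $T$, and \eqref{eq:spline} prove (D3). This concludes the proof of Theorem~\ref{thm:examples}(i).

\subsection{The classical residual estimator}
In both settings, $D_T$ contains all neighbors of $T$. Let $P_T$ be a minimizer in \eqref{eq:eta}. On $T$, we have $f-\LL U=(f-\KK U-\LL_0P_T)-\LL_0(U-P_T)$. Moreover, $[A\nabla U\cdot\nu]=[A\nabla(U-P_T)\cdot\nu]$. Inverse and trace estimates for the piecewise polynomial $U-P_T$ thus give
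\begin{equation}\label{eq:res}
 \eta^\res(T)\lesssim\eta(T)\qquad\text{for all }T\in\TT.
\end{equation}

Consider now linear Lagrange elements on any $\cS\in\mathbb S_\sigma$, with Galerkin solution $U$. If $S,S'$ share a facet $F$, then $W:=U_{S'}-U_S$ is affine and vanishes on $F$, so that $\nabla W$ is normal to $F$. Since $A$ is positive definite,
\[
 \norm{W}{H^1(\Omega_S)}\lesssim h_S^{1/2}\norm{[A\nabla U\cdot\nu]}{F}.
\]
For affine $W$, we also have $\norm{\LL W}{\Omega_S}\lesssim\norm{W}{H^1(\Omega_S)}$. Along chains of simplices, we obtain that
\begin{equation}\label{eq:p1}
 \norm{U-U_S}{H^1(\Omega_S)}+h_S\norm{f-\LL U_S}{\Omega_S}\lesssim\eta^\res\big(\{S'\in\cS:S'\subseteq\Omega_S\}\big).
\end{equation}
Together with reliability of the residual estimator \cite{ckns}, whose proof only requires coercivity, this shows that $\err(\cS)\lesssim\eta^\res(\cS)$. For $\cS=\TT$, the choice $P=U_T$ in \eqref{eq:eta} and \eqref{eq:p1} give $\eta\lesssim\eta^\res(\TT)$. With \eqref{eq:res}, it follows that the estimate $\norm{\nabla e}{\Omega}\lesssim\eta\simeq\beta(\TT)$ and \eqref{eq:local} remain valid for $\eta^\res$. The proofs of Theorem~\ref{thm:main}(i)--(v) use the indicators only through these two properties. This proves Theorem~\ref{thm:examples}(ii).

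Finally, suppose that the rate $s$ is possible on $\Omega=(0,1)^d$ with $\PP=\mathbb Q_p$. We apply the construction of Section~\ref{sec:splines} to the size functions of Theorem~\ref{thm:main}(iii). By \eqref{eq:res}, for all large $n$, this gives an admissible hierarchical mesh with $\#\TT\lesssim n$ and $\eta^\res(\TT)\le Cn^{-s}$. This is the defining property of the class $\mathbb A_s$. By \cite[Theorems~2.4 and~3.8]{ghp}, the algorithm of that work attains the rate of every class which contains $u$, provided that $\theta$ is sufficiently small. This proves Theorem~\ref{thm:examples}(iii).\qed

\begin{thebibliography}{BGGPV22}

\bibitem[BDD04]{bdd} P.~Binev, W.~Dahmen, and R.~DeVore. Adaptive finite element methods with convergence rates. \emph{Numer. Math.}, 97:219--268, 2004.

\bibitem[BDDP02]{bddp} P.~Binev, W.~Dahmen, R.~DeVore, and P.~Petrushev. Approximation classes for adaptive methods. \emph{Serdica Math. J.}, 28:391--416, 2002.

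\bibitem[BG17]{bg} A.~Buffa and C.~Giannelli. Adaptive isogeometric methods with hierarchical splines: Optimality and convergence rates. \emph{Math. Models Methods Appl. Sci.}, 27:2781--2802, 2017.

\bibitem[BGGPV22]{survey} A.~Buffa, G.~Gantner, C.~Giannelli, D.~Praetorius, and R.~V\'azquez. Mathematical foundations of adaptive isogeometric analysis. \emph{Arch. Comput. Methods Eng.}, 29:4479--4555, 2022.

\bibitem[BN10]{bn} A.~Bonito and R.~H. Nochetto. Quasi-optimal convergence rate of an adaptive discontinuous Galerkin method. \emph{SIAM J. Numer. Anal.}, 48:734--771, 2010.

\bibitem[CDD01]{cdd} A.~Cohen, W.~Dahmen, and R.~DeVore. Adaptive wavelet methods for elliptic operator equations: Convergence rates. \emph{Math. Comp.}, 70:27--75, 2001.

\bibitem[CDGV26]{cdgv} T.~Chaumont-Frelet, Z.~Dong, G.~Gantner, and M.~Vohral\'ik. On $p$-robust convergence and optimality of adaptive FEM driven by equilibrated-flux estimators. arXiv:2603.08887, 2026.

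\bibitem[CFPP14]{axioms} C.~Carstensen, M.~Feischl, M.~Page, and D.~Praetorius. Axioms of adaptivity. \emph{Comput. Math. Appl.}, 67:1195--1253, 2014.

\bibitem[CKNS08]{ckns} J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert. Quasi-optimal convergence rate for an adaptive finite element method. \emph{SIAM J. Numer. Anal.}, 46:2524--2550, 2008.

\bibitem[DKS16]{dks} L.~Diening, C.~Kreuzer, and R.~Stevenson. Instance optimality of the adaptive maximum strategy. \emph{Found. Comput. Math.}, 16:33--68, 2016.

\bibitem[D\"or96]{doerfler} W.~D\"orfler. A convergent adaptive algorithm for Poisson's equation. \emph{SIAM J. Numer. Anal.}, 33:1106--1124, 1996.

\bibitem[DS26]{ds} L.~Diening and J.~Storn. Optimal AFEM convergence for any bulk parameter smaller than one. arXiv:2610.39719, 2026.

\bibitem[FG08]{fg} P.~J. Frey and P.-L. George. \emph{Mesh Generation: Application to Finite Elements}. ISTE/Wiley, second edition, 2008.

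\bibitem[Gan17]{gantumur} T.~Gantumur. Convergence rates of adaptive methods, Besov spaces, and multilevel approximation. \emph{Found. Comput. Math.}, 17:917--956, 2017.

\bibitem[GHP17]{ghp} G.~Gantner, D.~Haberlik, and D.~Praetorius. Adaptive IGAFEM with optimal convergence rates: Hierarchical B-splines. \emph{Math. Models Methods Appl. Sci.}, 27:2631--2674, 2017. arXiv:1701.07764.

\bibitem[GP20]{gp} G.~Gantner and D.~Praetorius. Adaptive IGAFEM with optimal convergence rates: T-splines. \emph{Comput. Aided Geom. Design}, 81:101906, 2020.

\bibitem[Hof52]{hoffman} A.~J. Hoffman. On approximate solutions of systems of linear inequalities. \emph{J. Res. Nat. Bur. Standards}, 49:263--265, 1952.

\bibitem[Li26]{li} Y.~Li. Rate optimality of AFEM with maximum marking. arXiv:2611.03387, 2026.

\bibitem[PVMZ87]{peraire} J.~Peraire, M.~Vahdati, K.~Morgan, and O.~C. Zienkiewicz. Adaptive remeshing for compressible flow computations. \emph{J. Comput. Phys.}, 72:449--466, 1987.

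\bibitem[Sav98]{savare} G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.}, 152:176--201, 1998.

\bibitem[Ste07]{stevenson} R.~Stevenson. Optimality of a standard adaptive finite element method. \emph{Found. Comput. Math.}, 7:245--269, 2007.

\bibitem[Ste08]{stevenson08} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. \emph{Math. Comp.}, 77:227--241, 2008.

\bibitem[SZ90]{sz} L.~R. Scott and S.~Zhang. Finite element interpolation of nonsmooth functions satisfying boundary conditions. \emph{Math. Comp.}, 54:483--493, 1990.

\bibitem[Vee16]{veeser} A.~Veeser. Approximating gradients with continuous piecewise polynomial functions. \emph{Found. Comput. Math.}, 16:723--750, 2016.

\bibitem[ZZ87]{zz87} O.~C. Zienkiewicz and J.~Z. Zhu. A simple error estimator and adaptive procedure for practical engineering analysis. \emph{Internat. J. Numer. Methods Engrg.}, 24:337--357, 1987.

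\bibitem[ZZ92]{zz92} O.~C. Zienkiewicz and J.~Z. Zhu. The superconvergent patch recovery and a posteriori error estimates. Part~1: The recovery technique. \emph{Internat. J. Numer. Methods Engrg.}, 33:1331--1364, 1992.

\end{thebibliography}

\end{document}
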